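\documentclass[conference,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\def\eps{\epsilon}
\def\E{\mathbb{E}}
\def\prob{\mathbb{P}}
\def\cM{\mathcal{M}}
\def\cA{\mathcal{A}}
\DeclareMathOperator{\LCS}{LCS}
\DeclareMathOperator{\score}{score}

\begin{document}

\title{On the zero-error capacity of the deletion channel near its threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Binary codes of positive rate can correct any fraction of worst-case deletions below $\sqrt2-1$, and Hamai recently proved that they can do no better. We determine how fast the best rate vanishes at this threshold: against a fraction $\sqrt2-1-\eps$ of deletions it is $2^{-\Theta(1/\eps)}$. Earlier results place it between $2^{-O(\eps^{-2}\log(1/\eps))}$ and $O(\eps)$.

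As a consequence, when bits are deleted independently with small probability $d$, the best error exponent at a low rate $R$ is $\big(\sqrt2-1-\Theta(1/\log(1/R))\big)\log(1/d)+O(1)$.
\end{abstract}

\section{Introduction}

The binary deletion channel removes some bits of its input and delivers the others, with no indication of where the losses occurred. Its capacity is unknown, whether the deletions are random or chosen by an adversary. For random deletions, Kanoria and Montanari \cite{KM10} started from a point where the capacity is known, the noiseless channel, and worked out its behavior nearby. For worst-case deletions a much less obvious point of this kind has just been identified. The best rate is positive when the fraction of deletions is below
\[
p_*=\sqrt2-1
\]
\cite{BGH}, and it is zero from there on \cite{Hamai}. This paper determines the behavior of the capacity near $p_*$.

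Write $\LCS(u,v)$ for the length of a longest common subsequence of two words. A set of words of length $n$ corrects $\lfloor pn\rfloor$ deletions exactly when $\LCS(u,v)<(1-p)n$ for any two distinct members. Let $M(n,p)$ be the largest size of such a set of binary words. The zero-error capacity is $C_0(p)=\limsup_n n^{-1}\log M(n,p)$. All logarithms are binary.

\begin{thm}\label{thm:main}
There are constants $c_1,c_2,\eps_0>0$ such that, for every $0<\eps<\eps_0$ and all large enough $n$,
\begin{align}
2^{-c_2/\eps}\;\le\;\frac1n\log M(n,p_*-\eps)\;\le\;2^{-c_1/\eps}\,.
\end{align}
In particular, $C_0(p_*-\eps)=2^{-\Theta(1/\eps)}$.
\end{thm}

The capacity is thus flat to all orders at its threshold, and no power series describes it there. Bit flips behave very differently. At distance $\eps$ from their threshold $1/4$, the best rate lies between $\Omega(\eps^2)$ and $O(\eps^2\log(1/\eps))$ \cite{MRRW}.

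The theorem also applies to the channel of \cite{KM10}, which deletes each bit independently with probability $d$. Let $P_e(n,R,d)$ be the least average error probability of a code with $\lceil2^{Rn}\rceil$ messages on this channel. Let $E(R,d)=\limsup_n-n^{-1}\log P_e(n,R,d)$ be the reliability function.

\begin{coro}\label{coro:exponent}
For all small enough $R>0$ and all $0<d\le1/2$,
\begin{align*}
E(R,d)&\ge\Big(p_*-\frac{c_2}{\log(1/R)}\Big)\log\frac1d-1\,,\\
E(R,d)&\le\Big(p_*-\frac{c_1}{2\log(1/R)}\Big)\log\frac1d+1\,.
\end{align*}
\end{coro}

The proof explains the exponential. Good codewords must oscillate on many different scales. If only $K$ octaves are in use, two codewords oscillate in the same octave for a fraction of order at least $1/K$ of their length, and we show that these coincidences lengthen a common subsequence. So about $1/\eps$ octaves are needed. On the other hand, the rate is limited by the reciprocal of the scales in use, since two codewords that agree on all longer scales can be confused.

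Several things are left open. We obtain $c_1=1/700$ and a very large $c_2$, and we do not identify the constant in the exponent. Our codes are random rather than explicit. We also do not settle the threshold for alphabets of size $k\ge3$, where \cite{BGH} reaches $1-2/(k+\sqrt k)$.

\subsection{Related work}

For random deletions, the leading term of the capacity at small $d$ was also found in \cite{KMS}, and the expansion of \cite{KM10} was carried further in \cite{KM13}. Computer-assisted bounds now locate the capacity to within $0.01$ bits for every $d$ \cite{Papa}. These results do not concern error exponents or worst-case deletions.

The threshold for worst-case deletions was studied in \cite{KMTU,BM}. Bukh, Guruswami and H\aa stad \cite{BGH} proved that $C_0(p)>0$ for $p<p_*$. Their alphabet reduction, applied to a random outer code, gives rate $2^{-O(\eps^{-2}\log(1/\eps))}$ at $p_*-\eps$. We use their inner words, with a constant ratio between consecutive scales. The other change is in the outer code, which combines their idea of many scales with random letters.

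Guruswami, He and Li \cite{GHL} showed that the threshold is below $1/2$. Hamai \cite{Hamai} then proved $C_0(p_*)=0$, using two bounded walks that read the words from opposite ends. Together with the usual shortening argument, this gives $C_0(p_*-\eps)\le\eps/p_*$. We know of no better bound. Our converse does not use Hamai's theorem, and it contains another proof of it.

We borrow three devices for the converse. One is the regularity method for words \cite{APP,GHL}. Another is Plotkin's averaging argument \cite{Plotkin}. The third is the ``Green strategy'' of \cite{GHL}, which matches the other letter whenever both words are locally rich in it; we also keep their name \emph{flag} for such places. The new point is a way of folding words, by parenthesis matching of limited depth, under which the gains from all octaves add to the exact threshold value.

\section{Preliminaries}

We write $[a]=\{1,\dots,a\}$ and
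\[
\gamma=1-p_*=2-\sqrt2\,,\qquad \eta=\gamma/2=1-1/\sqrt2\,.
\]
Constants implied by $O(\cdot)$ are absolute. We use freely that $\LCS$ is superadditive under concatenation and cannot increase when letters are deleted.

This section contains two lemmas of a standard kind. The first serves the construction. A \emph{chain} is a subset of $[a]\times[b]$ that is totally ordered by the coordinatewise order. Two of its elements may share a coordinate. A chain has at most $a+b$ elements.

\begin{lemma}\label{lem:chain}
Let $Q\ge48$, let $X_1,\dots,X_a,Y_1,\dots,Y_b$ be independent and uniform on $[Q]$, and let $r$ be an integer. Put
\[
h_0=48\Big(\frac{a+b}{Q}+\sqrt{\frac{ab}{Q}}\,\Big)\,.
\]
With probability at least $1-2^{-h_0}$, every chain has fewer than $h_0$ elements $(x,y)$ with $X_x-Y_y=r$.
\end{lemma}
\begin{IEEEproof}
Let $h=\lceil h_0\rceil$. A chain of size $h$ is determined by its two multisets of coordinates, so there are at most $\binom{a+h}{h}\binom{b+h}{h}$ of them. In increasing order, each element of a chain involves a variable that no earlier element involves. Hence all $h$ equations hold with probability at most $Q^{-h}$. The union bound gives
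\[
\Big[\frac{e^2}{Q}\Big(1+\frac ah\Big)\Big(1+\frac bh\Big)\Big]^h
\le\Big[e^2\Big(\frac2{48}+\frac1{48^2}\Big)\Big]^h\le2^{-h}.
\]
\end{IEEEproof}

The second lemma reduces the converse to pairs of homogeneous words. Fix integers $K\ge1$ and $H\ge4$, and put $T=2^K$. A \emph{block} is a binary word of length $HT$. Longer words are cut from the left into blocks, and also into \emph{$T$-intervals} of length $T$.

Let $\cM$ be a multiset of blocks, of total length $\ell(\cM)$. An \emph{$\cM$-word} is a concatenation of all members of $\cM$ in some order. A word is \emph{$\cM$-regular} if it is a concatenation of $H^2$ $\cM$-words.

\begin{lemma}\label{lem:regular}
Let $R>T^{-1}\log(T+1)$, and let $n$ be large in terms of $K,H,R$. Any set of at least $2^{Rn}$ words of length $n$ contains distinct words $u,v$ with the following property. There are disjoint intervals $W_r$ of positions, each made of whole blocks, and multisets $\cM_r$ of at least $H$ blocks each, such that:
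\begin{enumerate}
\item[(a)] $u$ and $v$ have the same number of ones in every $T$-interval of every $W_r$;
\item[(b)] the restrictions of $u$ and $v$ to $W_r$ can each be made $\cM_r$-regular by deleting blocks;
\item[(c)] $\sum_rH^2\ell(\cM_r)\ge(1-3/H)\,n$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Let $\cA$ be the set of all blocks, $J=H^2$ and $\Lambda=H^2J^2|\cA|$. Choose an integer $G\ge H^2$ so large that
\[
\frac{|\cA|\log(G+1)}{HTG}<R-\frac{\log(T+1)}{T}\,.
\]
Ignore at most $n/H$ final positions, so that the rest consists of a multiple of $GJ^\Lambda$ blocks. For $0\le s\le\Lambda$, divide these blocks into consecutive \emph{groups of level $s$}, with $GJ^s$ blocks each.

For each word, record the number of ones in every $T$-interval and the multiset of blocks in every group of level $0$. There are fewer than $2^{Rn}$ records, so two distinct words $u,v$ have the same one. This gives (a). It also shows that $u$ and $v$ have the same multiset of blocks in every group of every level.

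Pick a block of $u$ uniformly at random, and let $\pi_s$ be the empirical distribution of the blocks in its group of level $s$. Then $\pi_\Lambda,\dots,\pi_0$ is a martingale of probability vectors, so $\sum_{s<\Lambda}\E\|\pi_s-\pi_{s+1}\|_2^2\le1$. By Cauchy--Schwarz, some $s<\Lambda$ satisfies
\[
\E\|\pi_s-\pi_{s+1}\|_1\le\sqrt{|\cA|/\Lambda}=1/(HJ)\,.
\]
Let the $W_r$ be the groups of level $s+1$. Each consists of $J$ groups of level $s$, and we let $\cM_r$ be the intersection of their $J$ multisets. Then (b) holds. If $\pi^1,\dots,\pi^J$ are the distributions of these groups and $\bar\pi$ is their mean, the fraction of blocks deleted from $W_r$ is
\[
\sum_{w\in\cA}\big(\bar\pi(w)-\min_j\pi^j(w)\big)\le\sum_{j=1}^J\|\pi^j-\bar\pi\|_1\,.
\]
Its average over $r$ is at most $1/H$. Finally, discard every $W_r$ with $|\cM_r|<H$. This loses a further fraction of at most $H/G\le1/H$, and (c) follows.
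\end{IEEEproof}

For a block $w$, let $\mu(w)$ be the sum, over its $T$-intervals, of the number of occurrences of the rarer letter in the interval. Let $\mu(\cM)$ be the sum of $\mu(w)$ over the members of $\cM$.

\section{Proof of the main theorem: Outline}

The theorem rests on two lemmas, which are proved in Section \ref{sec:proofs}. The first gives the codes.

\begin{lemma}\label{lem:achieve}
There is a constant $A$ such that, for every $K\ge48$ and all large enough $n$,
\[
\frac1n\log M(n,p_*-A/K)\ge2^{-4K}\,.
\]
\end{lemma}

The second says that regular words which oscillate enough on scales up to $T=2^K$ have a common subsequence that beats the threshold by order $1/K$.

\begin{lemma}\label{lem:converse}
Let $\cM$ have at least $H$ members and satisfy $\mu(\cM)\ge\eta\,\ell(\cM)$. If $u$ and $v$ are $\cM$-regular, then
\[
\LCS(u,v)\ge\Big(\gamma+\frac{c_0}{K+1}-O(1/H)\Big)H^2\ell(\cM)\,,
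\]
where $c_0=(\sqrt2-1)^2/(72\sqrt2)>1/600$.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
The lower bound is Lemma \ref{lem:achieve} with $K=\lceil A/\eps\rceil$.

For the upper bound, let $K=\lfloor1/(600\eps)\rfloor-1$ and $R=(K+2)2^{-K}$, and let $H$ be large in terms of $K$. Given a set of at least $2^{Rn}$ words, take $u,v$ from Lemma \ref{lem:regular}. We bound the $\LCS$ of their restrictions to each $W_r$.

If $\mu(\cM_r)\ge\eta\,\ell(\cM_r)$, we use (b) and Lemma \ref{lem:converse}. Otherwise we match, in every $T$-interval, all copies of the more frequent letter. This is possible by (a). Counting only the blocks of $u$ that are kept in (b), we obtain at least $(1-\eta)H^2\ell(\cM_r)$ matches. Since $1-\eta>0.7$, this is more than Lemma \ref{lem:converse} would give.

Summing over $r$ and using (c),
\[
\frac{\LCS(u,v)}{n}\ge\gamma+\frac{c_0}{K+1}-O(1/H)\ge\gamma+\eps\,.
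\]
Hence $M(n,p_*-\eps)<2^{Rn}$. For small $\eps$ we have $R\le2^{-1/(700\eps)}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary \ref{coro:exponent}]
For $p=p_*-c_2/\log(1/R)$, Theorem \ref{thm:main} gives a code of rate at least $R$ that corrects $\lfloor pn\rfloor$ deletions. It fails only if more than $pn$ bits are deleted, which has probability at most $2^nd^{pn}$.

For $p=p_*-c_1/(2\log(1/R))$, the theorem gives $M(n,p)\le2^{R^2n}$. In any code of rate $R$ with average error probability $P_e$, at least half of the messages have error probability at most $2P_e$. For large $n$, two of these messages have codewords with a common subsequence of length $\lceil(1-p)n\rceil$. That output has probability at least $d^{pn}2^{-n}$ under both messages, and it is decoded wrongly for one of them. Hence $2P_e\ge d^{pn}2^{-n}$.
\end{IEEEproof}

\section{Proofs of the Lemmas}\label{sec:proofs}

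Section \ref{sec:fold} shortens a word by merging pairs of opposite letters into positions that can match either letter. Section \ref{sec:flags} shows how to gain extra matches where two words are merged at the same scale. Section \ref{sec:scales} treats the inner words of the construction. The two lemmas are deduced in Section \ref{sec:final}.

\subsection{Folding}\label{sec:fold}

To \emph{fold} a block with \emph{depth} $t\ge0$, read it from left to right and build a list of \emph{slots}. Every slot has a letter, its \emph{head}, and is \emph{open} when it is created. On reading a letter $b$, look at the last $t$ slots.
\begin{itemize}
\item If one of them is open and has head $1-b$, \emph{close} the last such slot. The letter $b$ is then a \emph{filler}, and it is \emph{carried} by the slot that is currently last in the list.
\item Otherwise, append a new slot with head $b$.
\end{itemize}
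The \emph{content} of a slot is its head followed by the fillers it carries. The block is the concatenation of the contents. If the filler that closes slot $\alpha$ is carried by slot $\alpha+h$, then $\alpha$ has \emph{delay} $h$. A slot that is never closed has infinite delay. For example, folding $0001110$ with depth $2$ gives the contents $0\,|\,0\,|\,011\,|\,10$ and the delays $\infty,1,0,0$.

\begin{lemma}\label{lem:fold}
Let a block $w$ be folded with depth $t$.
\begin{enumerate}
\item[(a)] If slot $\alpha$ is open when slot $\alpha+h$ is created, and $h\le t$, then the two slots have the same head.
\item[(b)] If slot $\alpha$ has head $a$ and finite delay $h$, then $h<t$, the slots $\alpha,\dots,\alpha+h$ all have head $a$, and their contents include at least $h+1$ letters $1-a$. In particular, a filler differs from the head of the slot that carries it.
\item[(c)] If $t=T$, there are at least $\mu(w)$ fillers.
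\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) Just before slot $\alpha+h$ is created, $\alpha$ is among the last $t$ slots. A letter opposite to its head would therefore have become a filler.

(b) The bound $h<t$ holds by definition, and the heads agree by (a). The rule closes the last open slot with head $a$. So once $\alpha$ is closed, all of $\alpha,\dots,\alpha+h$ are closed. Their $h+1$ fillers lie in the contents of these slots.

(c) Consider the moment when a $T$-interval has just been read. By (a), the slots that were created during it and are still open have a common head $a$. (If there are none, choose any $a$.) Every letter $1-a$ of the interval is thus either a filler, or the head of a slot closed by a filler of the interval. A filler differs from the head of the slot it closes, so distinct letters $1-a$ give distinct fillers. Now sum over the $T$-intervals.
\end{IEEEproof}

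Two slots are \emph{compatible} unless both have infinite delay and their heads differ. A closed slot thus acts as a wildcard, and the next lemma turns matches of wildcards into true matches. From here to the end of Section \ref{sec:flags}, fix $0\le t<T$ and assume that every block is folded with depth $t$ or $t+1$.

\begin{lemma}\label{lem:perfect}
Let $\alpha$ and $\beta$ be compatible slots of two blocks, each followed by at least $T$ slots in its block. There is an $h\ge0$ such that the contents of $\alpha,\dots,\alpha+h$ and those of $\beta,\dots,\beta+h$ have a common subsequence of length $h+1$. Moreover, either $h=0$, or the heads of $\alpha+j$ and $\beta+j$ differ for all $0\le j\le h$.
\end{lemma}
\begin{IEEEproof}
If the heads agree, take $h=0$. Otherwise let $h$ be the smaller of the two delays, which is finite. By symmetry, assume it is the delay of $\beta$, and let $a$ be the head of $\alpha$.

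By Lemma \ref{lem:fold}(b) we have $h\le t$, the slots $\beta,\dots,\beta+h$ have head $1-a$, and their contents include $h+1$ letters $a$. Slot $\alpha$ has delay at least $h$, so it is open when $\alpha+1,\dots,\alpha+h$ are created. By Lemma \ref{lem:fold}(a), these slots all have head $a$. So $a^{h+1}$ is a common subsequence.
\end{IEEEproof}

\subsection{Flags and alignments}\label{sec:flags}

A \emph{frame} is a set of $T$ consecutive slots of a block, followed by at least $T$ more slots of that block. Halving a frame repeatedly gives its \emph{dyadic intervals}, of sizes $2^i$ with $0\le i\le K$.

Let $I$ be a dyadic interval of size $2^i$ whose first slot has head $a$. We call $I$ a \emph{flag of type $(i,a)$} if its contents include at least $2|I|-1$ letters $1-a$. There are $2(K+1)$ types. The flags of a frame that are maximal under inclusion are disjoint.

\begin{lemma}\label{lem:flags}
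Any $T$ consecutive slots of a block carry at most $2T$ fillers. If a frame carries $f$ fillers, its maximal flags cover at least $f/6$ slots.
\end{lemma}
\begin{IEEEproof}
A filler carried by one of $T$ consecutive slots closes one of them or one of the $T-1$ preceding slots. This proves the first claim.

Let $I$ be a dyadic interval with first head $a$ that is not a flag. It carries fewer than $2|I|$ fillers equal to $1-a$. A filler equal to $a$ closes a slot with head $1-a$. By Lemma \ref{lem:fold}(b), all slots from that one to the carrier have head $1-a$, so the closed slot lies in $I$. Hence $I$ carries at most $3|I|$ fillers in total.

A maximal flag $I$ is either the whole frame or half of a dyadic interval that is not a flag. In both cases it carries at most $6|I|$ fillers. Finally, a single slot that carries a filler is a flag, so every filler is carried inside a maximal flag.
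\end{IEEEproof}

For two frames $\xi,\xi'$, define $\score(\xi,\xi')$ as the sum of two counts:
\begin{itemize}
\item the number of $j\in[T]$ such that the $j$-th slots of $\xi$ and $\xi'$ are compatible;
\item the number of $j\in[T]$ such that these two slots lie in maximal flags of the same type.
\end{itemize}
In the second case the two flags have the same size, so they occupy the same positions in their frames.

Now let $u,v$ be concatenations of folded blocks, and number the slots of each word consecutively. Let $s(\alpha,\beta)$ be the score of the frames of $u$ and $v$ that start at slots $\alpha$ and $\beta$. Put $s(\alpha,\beta)=0$ if either frame does not exist.

\begin{lemma}\label{lem:align}
For every integer $\sigma\ge0$,
\[
\LCS(u,v)\ge\frac1T\sum_\alpha s(\alpha,\alpha+\sigma)\,.
\]
\end{lemma}
\begin{IEEEproof}
It suffices to bound the sum over one residue class of $\alpha$ modulo $T$ by $\LCS(u,v)$. Align slot $\alpha$ of $u$ with slot $\alpha+\sigma$ of $v$, and call this pair position $\alpha$. The pairs of frames in the sum occupy disjoint sets of positions. Within them, call a position \emph{marked} if its two slots are compatible. Call an interval of positions \emph{doubled} if it is a maximal flag of the same type in both words. The sum equals the number of marked positions plus the total length of the doubled intervals.

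Scan the positions from left to right. At the current position, do the first of the following that applies.
\begin{enumerate}
\item[(i)] If a doubled interval $I$ with first head $a$ starts here, match the word $a(1-a)^{2|I|-1}$, of length $2|I|$, and move past $I$.
\item[(ii)] If the position is marked, match the $h+1$ letters given by Lemma \ref{lem:perfect}, and move past these $h+1$ positions.
\item[(iii)] Move to the next position.
\end{enumerate}
The two heads agree at the start of a doubled interval. By the last assertion of Lemma \ref{lem:perfect}, step (ii) never passes over such a start. So every doubled interval is used in a step (i), and every marked position is covered by a step (i) or (ii).

Step (ii) gives one match for each position it covers, and step (i) gives two. The steps use disjoint, increasing ranges of slots in both words. Their matches therefore form a common subsequence of the required length.
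\end{IEEEproof}

\subsection{Words with separated scales}\label{sec:scales}

The words in this subsection are those of \cite[Section 3]{BGH}, with ratio $2$ between consecutive scales. Let $K\ge48$ and $\theta=\lceil\eta K\rceil/K$, so that $\eta\le\theta\le\eta+1/K$. For $i\in[K]$ put
\[
D_i=K2^{K-i}\,,\qquad S_i=K2^{K+i}\,.
\]
The infinite word $g_i$ consists of \emph{segments} of length $S_i$, whose \emph{leaders} are alternately $0$ and $1$. A segment with leader $a$ repeats the pattern $a^{(1-\theta)D_i}(1-a)^{\theta D_i}$, of length $D_i$.

\begin{lemma}\label{lem:span}
Let $z$ be a common subsequence of a substring of $g_i$ of length $x$ and a substring of $g_j$ of length $y$. Then
\[
|z|\le\theta(x+y)+2^{3-|i-j|}\min(x,y)+8S_K\,.
\]
\end{lemma}
\begin{IEEEproof}
The case $i=j$ is trivial, so assume $r=i-j>0$. The substring of $g_j$ meets at most $2y/D_j+4$ runs of equal letters. The substring of $g_i$ meets at most $x/S_i+2$ segments. Cut $z$ into maximal parts that each lie in one such run and one such segment. There are at most $2y/D_j+x/S_i+6$ parts.

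Consider a part with $h$ letters, all equal, that spans $x'$ positions of $g_i$. If its letter is not the leader of the segment, then $h\le\theta x'+D_i$. If it is the leader, then $h\le(1-\theta)x'+D_i$. Multiplying this by $\theta/(1-\theta)$ gives
\[
h\le\theta x'+D_i+\kappa h\,,\qquad\kappa=\frac{1-2\theta}{1-\theta}\,.
\]
The quantity $\kappa$ decreases with $\theta$ and equals $2\eta$ at $\theta=\eta$. Hence $0\le\kappa\le2\theta\le1$.

The letters of $z$ in one segment of $g_i$ come from an interval of $g_j$, and these intervals are disjoint. An interval of $g_j$ of length $y'$ contains at most $y'/2+S_j$ copies of either letter. So the leader parts have total length at most $y/2+S_j(x/S_i+2)$. Summing over all parts,
\begin{align*}
|z|&\le\theta(x+y)+D_i\Big(\frac{2y}{D_j}+\frac{x}{S_i}+6\Big)+S_j\Big(\frac{x}{S_i}+2\Big)\\
&\le\theta(x+y)+2^{1-r}(x+y)+8S_K\,.
\end{align*}
Here we used $D_i/D_j=S_j/S_i=2^{-r}$ and $D_i/S_i\le2^{-r}$.

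This proves the lemma if $x+y\le4\min(x,y)$. Otherwise $|z|\le\min(x,y)<(x+y)/4\le\theta(x+y)$.
\end{IEEEproof}

\subsection{Proofs of Lemmas \ref{lem:achieve} and \ref{lem:converse}}\label{sec:final}

\begin{IEEEproof}[Proof of Lemma \ref{lem:achieve}]
Put $B=KS_K$ and $F=K^22^KB=K^42^{3K}$. A \emph{tile of index $i$} is a prefix of $g_i$. For $j\in[K]$, a \emph{page of class $j$} is a word of length $F$ formed from $a_j=F/(2^jB)$ tiles, each of length $2^jB$. Note that $a_j\ge K^2$.

\emph{A library of pages.}
Draw $K$ pages of each class, choosing all tile indices independently and uniformly in $[K]$. Apply Lemma \ref{lem:chain} to the tile indices of each pair of distinct members of this library, and to each difference $|r|<K$. Here $h_0\ge96K$, so the total failure probability is at most $2K^52^{-96K}<1$. Fix a library for which nothing fails.

Consider two distinct members, of classes $j\le j'$, and a chain of pairs of their tiles. Give each pair, with indices $i,i'$, the weight $2^{3-|i-i'|}$ times the length $2^jB$ of the shorter tile. Since $\sum_r2^{3-|r|}\le24$, the total weight of the chain is at most
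\begin{align}
&24\cdot2^jB\cdot48\Big(\frac{a_j+a_{j'}}{K}+\sqrt{\frac{a_ja_{j'}}{K}}\,\Big)\nonumber\\
&\qquad\qquad=O\Big(\frac FK+\frac{2^{-|j-j'|/2}F}{\sqrt K}\Big)\,.\label{eq:page}
\end{align}

\emph{The code.}
Let $L=\lfloor n/F\rfloor$. Draw $\lceil2^{L/K}\rceil$ words, each a concatenation of $L$ independent uniform members of the library. For each pair of words, apply Lemma \ref{lem:chain} to the members themselves, with $Q=K^2$ and $r=0$. Apply it also to their classes, with $Q=K$ and every $|r|<K$. Each application fails with probability at most $2^{-48L/K}$. So for large $n$ we can fix the words so that, for any two of them, every chain of pairs of pages contains:
\begin{enumerate}
\item[(i)] $O(L/K)$ pairs of equal members;
\item[(ii)] $O(L/\sqrt K)$ pairs with any given difference of classes.
\end{enumerate}

\emph{Common subsequences.}
Let $z$ be a common subsequence of two of these words. Split it into parts $z_c$, one for each pair $c$ of tiles in which it matches some letters. These pairs form a chain, so there are at most $n/B$ of them. Let $i_c,i'_c$ be the indices of the two tiles, and let $x_c,y_c$ be the lengths that $z_c$ spans in them. Then $\sum_cx_c\le n$ and $\sum_cy_c\le n$. Lemma \ref{lem:span} gives
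\[
|z|\le2\theta n+\frac{8n}{K}+\sum_c2^{3-|i_c-i_c'|}\min(x_c,y_c)\,.
\]
Group the last sum by pairs of pages. These form a chain with at most $2L$ elements. A pair of equal members contributes at most $8F$, and any other pair is bounded by \eqref{eq:page}. By (i) and (ii), the sum is
\[
O\Big(\frac{LF}{K}+\frac{L}{\sqrt K}\sum_r\frac{2^{-|r|/2}F}{\sqrt K}\Big)=O(n/K)\,.
\]
Hence $|z|\le(\gamma+O(1/K))n$.

Append zeros to reach length $n$. This increases each $\LCS$ by at most $2F$, so for large $n$ all of them are below $(\gamma+A/K)n$ with an absolute constant $A$. We may assume $A/K<p_*$, since otherwise the claim is trivial, and then the words are distinct. The rate is at least $1/(2KF)\ge2^{-4K}$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma \ref{lem:converse}]
Write $\ell=\ell(\cM)$, and regard repeated members of $\cM$ as distinct.

\emph{Choice of the depths.}
Give every member depth $0$. Then raise the depths by one, one member at a time and in cyclic order, until all equal $T$. At every stage the depths lie in $\{t,t+1\}$ for some $t<T$. Let $q$ be the total number of fillers in the folded members. It starts at $0$, and it ends at a value of at least $\mu(\cM)\ge\eta\ell$, by Lemma \ref{lem:fold}(c). Each step changes it by at most $HT\le\ell/H$. Stop when $q$ first reaches $\eta\ell$, so that
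\begin{align}
q=\big(\eta+O(1/H)\big)\ell\,.\label{eq:q}
\end{align}
Fold each block of $u$ and $v$ with the depth of the corresponding member. Every $\cM$-word then has $N=\ell-q\ge\ell/2$ slots. Of these, $q$ are closed and $\ell-2q$ have infinite delay.

Let $\Xi$ be the collection of all frames in the members of $\cM$. In each member, all but $2T-1$ slots start a frame. Since $T|\cM|=\ell/H$, we have $|\Xi|=(1-O(1/H))N$.

\emph{Averaging over shifts.}
Average Lemma \ref{lem:align} over $\sigma\in[HN]$. If $\alpha$ lies in one of the first $H^2-H$ $\cM$-words of $u$, then the slots $\alpha+1,\dots,\alpha+HN$ of $v$ include $H-1$ complete $\cM$-words. Scores are nonnegative, so
\begin{align}
\LCS(u,v)&\ge\frac{(H^2-H)(H-1)}{HNT}\sum_{\xi,\xi'\in\Xi}\score(\xi,\xi')\nonumber\\
&=\big(1-O(1/H)\big)H^2N\,\frac{\E\,\score(\xi,\xi')}{T}\,,\label{eq:avg}
\end{align}
where $\xi,\xi'$ are independent and uniform in $\Xi$.

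\emph{Compatible slots.}
For each $j$, the $j$-th slot of $\xi$ is uniform on a set of $|\Xi|$ of the $N$ slots. Let $n_a$ count the slots with head $a$ and infinite delay, so that $n_0+n_1=\ell-2q$. The $j$-th slots of $\xi$ and $\xi'$ are incompatible with probability at most
\begin{align}
\frac{2n_0n_1}{N^2}+O(1/H)\le\frac{(\ell-2q)^2}{2N^2}+O(1/H)\,.\label{eq:compat}
\end{align}

\emph{Flags.}
Every slot other than the first $T$ and the last $2T$ of its block lies in exactly $T$ frames. By Lemma \ref{lem:flags}, the excluded slots carry at most $6T$ fillers per block. So $\xi$ carries on average at least $T(q/N-O(1/H))$ fillers.

Let $P_{j,\tau}$ be the probability that the $j$-th slot of $\xi$ lies in a maximal flag of type $\tau$. By Lemma \ref{lem:flags} again,
\[
\sum_{j,\tau}P_{j,\tau}\ge\frac T6\Big(\frac qN-O(1/H)\Big)\,.
\]
The second count in the score has expectation $\sum_{j,\tau}P_{j,\tau}^2$. There are $2(K+1)T$ pairs $(j,\tau)$, so Cauchy--Schwarz gives
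\begin{align}
\frac1T\sum_{j,\tau}P_{j,\tau}^2\ge\frac{(q/N)^2}{72(K+1)}-O(1/H)\,.\label{eq:gain}
\end{align}

\emph{Conclusion.}
Combining \eqref{eq:avg}, \eqref{eq:compat} and \eqref{eq:gain},
\[
\frac{\LCS(u,v)}{H^2\ell}\ge\frac N\ell\Big(1-\frac{(\ell-2q)^2}{2N^2}+\frac{(q/N)^2}{72(K+1)}\Big)-O\Big(\frac1H\Big).
\]
By \eqref{eq:q}, up to errors $O(1/H)$ we have $N/\ell=1/\sqrt2$ and $(\ell-2q)/\ell=q/N=\sqrt2-1$. The right side is therefore
\[
\frac{1-(\sqrt2-1)^2}{\sqrt2}+\frac{(\sqrt2-1)^2}{72\sqrt2\,(K+1)}-O(1/H)\,.
\]
The first term equals $2-\sqrt2=\gamma$, and the second equals $c_0/(K+1)$.
\end{IEEEproof}

\end{document}
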